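\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\adj}{adj}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
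\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Riesz Bases for Quasi-Periodic Schr\"odinger Operators]{A Criterion for
Uniformly Localized Riesz Bases of Non-Self-Adjoint Quasi-Periodic
Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators in $\ell^2(\bbZ)$ with a complex-valued
analytic quasi-periodic potential and one Diophantine frequency. For almost
every such potential, we prove that a uniformly localized Riesz basis of
eigenvectors exists if and only if the Lyapunov exponent has no zeros. In that
case the basis exists for every phase, the operator is similar to a normal
operator, and the spectrum is a finite union of closed $C^\infty$ curves.

When the Lyapunov exponent has zeros, we obtain local versions of these results
on the set where it is positive.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

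This paper concerns eigenvector expansions for the operators $H_\theta$ in
$\ell^2(\bbZ)$ given by
\begin{equation}
(H_\theta u)(n)=u(n+1)+u(n-1)+v(\theta+n\alpha)u(n), \quad n\in\bbZ,\;
\theta\in\bbR.   \label{1.1}
\end{equation}
The frequency $\alpha$ is fixed and Diophantine: for some $\kappa\in(0,1]$ and
$\tau\geq1$,
\begin{equation}
\|k\alpha\|_{\bbT}:=\dist(k\alpha,\bbZ)\geq\kappa|k|^{-\tau},\quad
k\in\bbZ\setminus\{0\}.   \label{1.2}
\end{equation}
The potential $v$ is \emph{complex-valued} and belongs, for a fixed $h>0$, to
the Banach space
\begin{equation}
\cA_h=\Big\{v(\theta)=\sum_{k\in\bbZ}\hat v_ke^{2\pi ik\theta}\,\Big|\,
\sum_{k\in\bbZ}|\hat v_k|e^{2\pi h|k|}<\infty\Big\}.   \label{1.3}
\end{equation}
The spectrum of $H_\theta$ is independent of $\theta$ (see Section \ref{s2}) and
is denoted by $\Sigma$. The transfer matrices and the Lyapunov exponent are
\begin{align}
M_n(\theta)&=\prod_{k=n}^{1}
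\begin{pmatrix}E-v(\theta+k\alpha)&-1\\1&0\end{pmatrix},   \label{1.4}\\
L(E)=L(v,E)&=\inf_{n\geq1}\frac1n\int_0^1\log\|M_n(\theta)\|\,d\theta,
\quad E\in\bbC.   \label{1.5}
\end{align}

To give a meaning to ``almost every potential'', let $\xi_k$, $k\in\bbZ$, be
independent and uniformly distributed in the unit disk of $\bbC$, and put
\begin{equation}
\xi(\theta)=\sum_{k\in\bbZ}(1+k^2)^{-1}e^{-2\pi h|k|}\,\xi_k\,
e^{2\pi ik\theta}.   \label{1.6}
\end{equation}
The law of $\xi$ has compact support in $\cA_h$. A property holds for
\emph{almost every} $v\in\cA_h$ if, for each $v_*\in\cA_h$, it holds for
$v_*+\xi$ with probability one. Such a property is prevalent in the sense of
\cite{HSY92}. In particular, it holds on a dense subset of $\cA_h$.

We need two notions of basis. The second goes back to \cite{DJLS96}.

\begin{definition} \label{d1.1}
A system $\{u_j\}_{j\in J}\subset\ell^2(\bbZ)$ is a Riesz basis if it is the
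image of an orthonormal basis under a bounded operator with bounded inverse. It
is uniformly localized if there are $C,c>0$ and sites $x_j\in\bbZ$ such that
\begin{equation}
|u_j(n)|\leq Ce^{-c|n-x_j|},\quad n\in\bbZ,\; j\in J.   \label{1.7}
\end{equation}
\end{definition}

By a \emph{closed $C^\infty$ curve} we mean the image of a $C^\infty$ map from
$\bbT=\bbR/\bbZ$ to $\bbC$ that is nonconstant on every arc. Our principal
result is the following.

\begin{theorem} \label{t1.2}
Assume \eqref{1.2}. For almost every $v\in\cA_h$, the following are
equivalent:\\
$(i)$ $L(E)>0$ for all $E\in\bbC$.\\
$(ii)$ For some $\theta\in\bbR$, the operator $H_\theta$ has a uniformly
localized Riesz basis of eigenvectors.\\
$(iii)$ For every $\theta\in\bbR$, the operator $H_\theta$ has a uniformly
localized Riesz basis of eigenvectors, with constants independent of $\theta$.\\
If these conditions hold, then $\Sigma$ is a finite union of closed $C^\infty$
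curves.
\end{theorem}

\begin{corollary} \label{c1.3}
For almost every $v\in\cA_h$ satisfying $(i)$, and for every $\theta\in\bbR$, the
operator $H_\theta$ is similar to a normal operator, and hence is a spectral
operator of scalar type in the sense of Dunford. There are $C,c>0$, independent
of $\theta$, such that
\begin{equation}
\big\|(H_\theta-z)^{-1}\big\|\leq\frac{C}{\dist(z,\Sigma)},\qquad
|f(H_\theta)(a,b)|\leq Ce^{-c|a-b|}\sup_\Sigma|f|   \label{1.8}
\end{equation}
for all $z\notin\Sigma$, all $a,b\in\bbZ$, and all bounded functions $f$ on
$\Sigma$. The eigenvectors form an unconditional basis in $\ell^p(\bbZ)$ for each
$p\in[1,\infty)$.
\end{corollary}

\begin{remark} \label{r1.4}
$(i)$ The theorem is non-perturbative. It needs no largeness of the coupling
beyond $L>0$ and no assumption on the shape of $v$. It excludes no phase and no
Diophantine frequency.\\
$(ii)$ The phenomenon is a non-self-adjoint one. No real-valued $v$ satisfies
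condition $(iii)$ of Theorem \ref{t1.2}; see Remark \ref{r7.1}. Thus ``almost
every'' cannot be replaced by ``every''.
\end{remark}

Theorem \ref{t1.2} will be derived from a local result, which allows $L$ to have
zeros and so covers operators with mobility edges. We write
$u^\top u'=\sum_nu(n)u'(n)$, without complex conjugation, and call $u$
\emph{normalized} if $u^\top u=1$.

\begin{theorem} \label{t1.5}
Assume \eqref{1.2}. For almost every $v\in\cA_h$ the following holds with
$\cU=\{E\in\bbC\,|\,L(E)>0\}$. Let $\cC\subset\cU$ be compact and
$\varepsilon>0$. Then there is $C>0$ such that $(i)$ and $(ii)$ hold for every
$\theta\in\bbR$.\\
$(i)$ Each eigenvalue $E_j\in\cC$ of $H_\theta$ is algebraically simple. It has a
normalized eigenvector $u_j$ such that, for some $x_j\in\bbZ$,
\begin{equation}
|u_j(n)|\leq Ce^{-(L(E_j)-\varepsilon)|n-x_j|},\quad n\in\bbZ.   \label{1.9}
\end{equation}
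$(ii)$ For each $\Delta\subset\cC$, the series
$\Pi(\Delta)=\sum_{E_j\in\Delta}u_ju_j^\top$ converges strongly and
unconditionally to a projection of norm at most $C$ that commutes with
$H_\theta$. The restriction of $H_\theta$ to $\ker\Pi(\cC)$ has no spectrum in
the interior of $\cC$.\\
$(iii)$ The set $\Sigma\cap\cU$ is the image of a one-dimensional manifold without
boundary under a proper $C^\infty$ map into $\cU$ that is nonconstant on every
arc.
\end{theorem}

These results are motivated by the periodic theory. The spectrum of a Hill
operator with a complex potential consists of analytic arcs \cite{Ro63}.
Gesztesy and Tkachenko determined when such an operator is spectral of scalar
type \cite{GT09}, and when its periodic or antiperiodic root vectors contain a
Riesz basis \cite{GT12}. The latter criterion was extended to singular
potentials and Dirac operators in \cite{DM12}. There the basis property is
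decided by a sequence of isolated pairs of close eigenvalues, which are
controlled by the Floquet discriminant and the Dirichlet spectrum. We ask the
same questions about spectrum, spectrality and bases for quasi-periodic
potentials, in the discrete setting \eqref{1.1}. Now there is no discriminant,
no eigenvalue is isolated, and close eigenvalues occur on all scales.

The study of \eqref{1.1} for complex $v$ began with Sarnak's example
$v(\theta)=\lambda e^{2\pi i\theta}$ \cite{Sa82}; see also \cite{BF21}. Spectra
of related solvable classes were found in \cite{WYZ24a}, \cite{WYZ24b}. For
general complex analytic $v$, Avila's global theory \cite{Av15} is available, and
\cite{WWYZ23} relates it to winding numbers and to the density of states. In
physics these operators are called non-Hermitian quasicrystals \cite{Lo19}.

Uniformly localized bases have been obtained in special situations. The KAM
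method of \cite{BLS83}, \cite{Cr83}, \cite{Po83} diagonalizes $H_\theta$ at large
coupling when the differences $v(\theta+k\alpha)-v(\theta)$ obey a suitable lower
bound. There are also results for real monotone potentials \cite{JK19} and for
discontinuous Haar series with random coefficients \cite{Ch14}. For real analytic
$v$, positivity of $L$ gives Anderson localization for typical frequencies or
phases \cite{BG00}, \cite{GJ26}, and Cantor spectrum for almost every frequency
\cite{GS11}. Completeness of the eigenvectors then comes from the spectral
theorem, and there can be phases with no eigenvalues at all \cite{JS94}. We know
of no earlier Riesz basis theorem for general complex analytic potentials.

The mechanism is a count of dimensions. A collision of two complex eigenvalues
imposes two real conditions, while the phase supplies one real parameter. One may
therefore hope to avoid collisions at all phases at once. Proposition \ref{p4.3}
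makes this quantitative for the restrictions of $H_\theta$ to finite intervals.
The main obstacle is that an analytic perturbation cannot change the potential at
one site alone. We overcome it by reducing the problem to a polylogarithmic
number of sites and interpolating only near them.

Several tools are borrowed. Schur complements, Cartan-type estimates, resultants
and the matching of eigenvectors between scales are used as in \cite{Bo05},
\cite{GS08}, \cite{GS11}. Randomizing the sampling function to separate
eigenvalues at all phases is an idea of Chulaevsky \cite{Ch14}. The
single-site average in Section \ref{s4} is a fractional moment bound in the
spirit of \cite{AM93}. That complex noise separates the eigenvalues of a
non-normal matrix is the theme of \cite{BGKS23}.

We close with notation. Intervals of $\bbZ$ are written $[a,b]$. For a finite set
$\Lambda\subset\bbZ$, $H_\Lambda=H_\Lambda(v,\theta)$ is the restriction of
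$H_\theta$ to $\Lambda$, and $G_\Lambda(z)=(H_\Lambda-z)^{-1}$. We put
$\|G_\Lambda(z)\|=\infty$ for $z\in\sigma(H_\Lambda)$. Vectors and matrices are
extended by zero when needed. Eigenvalues of matrices are counted with algebraic
multiplicity. The symbol $\|\cdot\|$ is the $\ell^2$-norm or the associated
operator norm, and $\|\cdot\|_\infty$ is the supremum over the sites or over real
$\theta$. The letter $C$ denotes positive constants that may change from line to
line.

\section{Transfer Matrix Preliminaries} \label{s2}

We begin with some elementary facts about \eqref{1.1}. If $H_\theta u=Eu$, then
$u(\cdot+k)$ is an eigenvector of $H_{\theta+k\alpha}$ with the same eigenvalue.
Each $H_{\theta'}$ is a strong limit of translates of $H_\theta$, and likewise for
the adjoints. Lower bounds for $H_\theta-z$ and its adjoint pass to such limits,
so the spectrum is independent of $\theta$. Since the matrix of $H_\theta$ is
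symmetric, eigenvectors with different eigenvalues satisfy $u^\top u'=0$. Since
the Wronskian is constant, all eigenspaces are one-dimensional.

For an interval $I$, let $f_I=\det(E-H_I)$, with $f_\emptyset=1$. Up to signs, the
transfer matrix across $[a,b]$ has the entries $f_{[a,b]}$, $f_{[a+1,b]}$,
$f_{[a,b-1]}$ and $f_{[a+1,b-1]}$. Cramer's rule gives
\begin{equation}
|G_{[a,b]}(E)(y,z)|=|f_{[a,y-1]}f_{[z+1,b]}|/|f_{[a,b]}|,\quad
a\leq y\leq z\leq b.   \label{2.1}
\end{equation}

We use two known results about $L$. First, $L(v,E)$ is continuous on
$\cA_h\times\bbC$; see \cite{BJ02} and, for complex cocycles, \cite{AJS14}.
Second, $\limsup_n n^{-1}\max_{\theta\in\bbR}\log\|M_n(\theta)\|\leq L$, by
Furman's theorem \cite{Fu97}. Together with submultiplicativity and compactness,
they imply that for each $\eta>0$,
\begin{equation}
\|M_n(\theta)\|\leq C_\eta e^{n(L+\eta)},\quad n\geq0,\;\theta\in\bbR,
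\label{2.2}
\end{equation}
uniformly for $(v,E)$ in a compact set.

The next lemma is a standard form of Cartan's estimate.

\begin{lemma} \label{l2.1}
Let $g$ be holomorphic for $|z|<4R$, with $|g|\leq1$ and $|g(0)|\geq e^{-X}$,
where $X\geq1$. Then $g$ has at most $CX$ zeros in $|z|\leq2R$. If $0<r\leq1/2$,
$|z|\leq R$, and $z$ has distance at least $rR$ from these zeros, then
$|g(z)|\geq r^{CX}$. Here $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Jensen's formula bounds the number of zeros by $X/\log2$. Divide $g$ by the
Blaschke product of its zeros in the disk $|z|<2R$. By Harnack's inequality, the
quotient has modulus at least $e^{-3X}$ for $|z|\leq R$. Each Blaschke factor has
modulus at least $r/3$ at the point $z$.
\end{proof}

From here until the end of Section \ref{s4}, we fix $v_*\in\cA_h$, the compact
support $\cK$ of the law of $v_*+\xi$, and numbers $0<c<\gamma$ and $C_0>0$. The
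set
\begin{equation}
\cP=\{(v,E)\in\cK\times\bbC\,|\,|E|\leq C_0,\;L(v,E)\geq\gamma\}   \label{2.3}
\end{equation}
is compact. Constants, and the meaning of ``large'', depend only on these data
and on $\alpha$ and $h$.

We need a large deviation estimate of the type introduced in \cite{BG00}. We
include a proof, since we also use the structure of the exceptional set.

\begin{lemma} \label{l2.2}
Let $\nu=1/(4\tau)$. For large $n$ and all $(v,E)\in\cP$, there is a union
$\Theta\subset\bbT$ of at most $n^2$ arcs, each of length at most
$\exp(-n^\nu)$, such that
\begin{equation}
\log\|M_n(\theta)\|\geq nL-Cn^{1-\nu},\quad\theta\in\bbT\setminus\Theta.
\label{2.4}
\end{equation}
\end{lemma}
\begin{proof}
The function $\mu(y)=\max_{x\in\bbR}\log\|M_n(x+iy)\|$ is convex on $[-h,h]$ and
takes values in $[0,Cn]$. Hence $\mu(y)\leq\mu(0)+Cn|y|$. Also $\mu(0)\geq nL$ by
\eqref{1.5}. Let the maximum defining $\mu(0)$ be attained at $\theta_*$, and put
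$\theta_k=\theta_*+k\alpha$. The one-step matrices and their inverses are
bounded, so
\[
\log\|M_n(\theta_k)\|\geq\mu(0)-Ck,\quad k\geq0.
\]

By Dirichlet's theorem, there is a reduced fraction $p/q$ with $q\leq n^{1/2}$
and $|q\alpha-p|\leq n^{-1/2}$. Then \eqref{1.2} gives $q\geq n^{2\nu}/C$. So the
points $\theta_k$, $0\leq k<q$, are $\rho$-dense in $\bbT$ with
$\rho=Cn^{-2\nu}$.

For each such $k$, choose the entry of $M_n$ that is largest at $\theta_k$. On
the disk $|\theta-\theta_k|<4\rho$ it is bounded by $\exp(\mu(0)+Cn\rho)$.
Divided by this bound, it satisfies the hypotheses of Lemma \ref{l2.1} with
$R=\rho$ and $X=Cn^{1-2\nu}$. Take $r=\exp(-n^\nu)$. Then \eqref{2.4} holds
outside a total of at most $CqX\leq n^2$ arcs of length $2r\rho\leq r$.
\end{proof}

\section{Local Characteristic Functions of Finite Sections} \label{s3}

In this section $N$ is large and $\Lambda=[1,N]$. We put
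\begin{equation}
n=\big\lceil(\log N)^{2/\nu}\big\rceil,\quad m=n^5,\quad R=e^{-m}.   \label{3.1}
\end{equation}
Fix a \emph{base point} $(v_0,\theta_0,E_0)$ with $(v_0,E_0)\in\cP$ and
$\theta_0\in\bbR$. We identify $W\in\bbC^\Lambda$ with a diagonal matrix and
$z\in\bbC$ with a constant vector, and we set
\begin{equation}
T(W)=H_\Lambda(v_0,\theta_0)-E_0+W.   \label{3.2}
\end{equation}
The first lemma replaces $\det T(W)$ by a determinant of size at most $m$.

\begin{lemma} \label{l3.1}
There are a set $\cB\subset\Lambda$ with $1\leq|\cB|\leq m$ and a holomorphic
function $F$ on $\{W\in\bbC^\Lambda\,|\,\|W\|_\infty<R\}$ with the following
properties.\\
$(i)$ $|F|\leq1$, and $\det T(W)/F(W)$ is holomorphic and has no zeros.\\
$(ii)$ $F$ is affine in each variable $W(b)$, $b\in\cB$, and the coefficient of
$\prod_{b\in\cB}W(b)$ equals $e^{-m}$.\\
$(iii)$ If $T(W)$ is invertible, then for $a,b\in\Lambda$,
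\begin{equation}
\big|F(W)\,T(W)^{-1}(a,b)\big|\leq e^{-c|a-b|},\quad
|F(W)|\geq e^{-m}\max\big(1,\|T(W)^{-1}\|\big)^{-m}.   \label{3.3}
\end{equation}
$(iv)$ $|F(W)-F(W')|\leq\max_{x\in\Lambda}|W(x)-W'(x)|\,e^{-c\dist(x,\cB)}$.
\end{lemma}
\begin{proof}
Let $\eta=(\gamma-c)/2$. Call $x\in\Lambda$ \emph{regular} if one of the four
intervals $I_x=[x-n+i,x+n-j]$, $i,j\in\{0,1\}$, satisfies
\begin{equation}
|G_{I_x}(E_0)(y,z)|\leq e^{\eta n-\gamma|y-z|},\quad y,z\in I_x.   \label{3.4}
\end{equation}
Apply Lemma \ref{l2.2} with length $2n+1$. If
$\theta_0+(x-n-1)\alpha\notin\Theta$, then one of the four determinants $f_{I_x}$
has modulus at least $e^{(2n+1)L-o(n)}$. Hence $x$ is regular, by \eqref{2.1} and
by \eqref{2.2} with $\eta/4$ in place of $\eta$. The arcs of $\Theta$ have length
at most $\exp(-(\log N)^2)<\kappa N^{-\tau}$, so each contains at most one of
these phases. Thus at most $(2n+1)^2$ sites of $\Lambda$ fail to be regular.

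Let $\cB_0$ consist of these sites together with $1$ and $N$. Consider the maximal
intervals $[p,q]\subset\Lambda$ all of whose points have distance greater than $n$
from $\cB_0$. To each of them assign
\[
J=\bigcup_{x\in[p,q]}I_x=[\min I_p,\max I_q].
\]
The intervals $J$ lie in $\Lambda$ and are separated from one another by points of
$\cB_0$. Let $\Omega$ be their union and $\cB=\Lambda\setminus\Omega$. Then
$1\leq|\cB|\leq Cn^3$.

For matrices indexed by subsets of $\bbZ$ we use the submultiplicative norm
\[
\|Q\|_c=\max_y\sum_z|Q(y,z)|e^{c|y-z|}.
\]
For $y\in J$, let $I(y)$ be $I_p$, $I_y$ or $I_q$ according as $y<p$,
$p\leq y\leq q$ or $y>q$. Put $Q(y,z)=G_{I(y)}(E_0)(y,z)$. Then
$Q\,(H_\Omega-E_0)=I+Z$, where row $y$ of $Z$ has at most two nonzero entries.
They occur at sites $z\in\Omega\setminus I(y)$ adjacent to an endpoint $z'$ of
$I(y)$, and they equal $G_{I(y)}(E_0)(y,z')$. By the choice of $I(y)$, such an
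endpoint satisfies $|y-z'|\geq n-1$. So \eqref{3.4} yields
$\|Z\|_c\leq Ce^{-\eta n}$ and $\|Q\|_c\leq Ce^{\eta n}$. By Neumann series, the
block $T_{\Omega\Omega}(W)$ of $T(W)$ is invertible for $\|W\|_\infty<R$, and its
inverse $\Gamma(W)$ satisfies $\|\Gamma(W)\|_c\leq e^{\gamma n}$.

Now define
\begin{equation}
S(W)=T_{\cB\cB}(W)-T_{\cB\Omega}\Gamma(W)T_{\Omega\cB},\qquad
F(W)=e^{-m}\det S(W).   \label{3.5}
\end{equation}
Then $\|S\|_c\leq Ce^{\gamma n}$. A determinant is bounded by the product of the
$\ell^1$-norms of its rows. Apply this to the minors of the matrices
$\big(e^{\pm c(y-z)}S(y,z)\big)$, which are diagonal conjugates of $S$. It gives
\begin{equation}
|\det S|+\|\adj S\|_c\leq e^{Cn^4}.   \label{3.6}
\end{equation}
Since $m=n^5$ and $\det T=\det T_{\Omega\Omega}\det S$, we obtain $(i)$. For
$b\in\cB$, the variable $W(b)$ occurs in $S$ only as a summand of the entry
$(b,b)$. This gives $(ii)$.

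The first bound in $(iii)$ follows from \eqref{3.6} and the Schur formula
\[
T^{-1}=\Gamma+(I_\cB-\Gamma T_{\Omega\cB})\,S^{-1}\,(I_\cB-T_{\cB\Omega}\Gamma).
\]
The second holds because $S^{-1}$ is a submatrix of $T^{-1}$. Finally,
\[
S(W)-S(W')=(W-W')|_\cB+T_{\cB\Omega}\,\Gamma(W)\,(W-W')|_\Omega\,\Gamma(W')\,
T_{\Omega\cB}.
\]
The rows of this matrix have $\ell^1$-norm at most $Ce^{2\gamma n}$ times the
maximum in $(iv)$. Replacing the rows of the determinant one at a time proves
$(iv)$.
\end{proof}

By $(i)$, the zeros of $z\mapsto F(W-z)$ are exactly the eigenvalues of $T(W)$ in
the domain of this function, with the same multiplicities.

For a function $w$ on $\bbT$, write $\wt w(x)=w(\theta_0+x\alpha)$,
$x\in\Lambda$. The next lemma shows that, as far as $F$ is concerned, a change of
the potential on $\cB$ can be imitated by a trigonometric polynomial of low
degree.

\begin{lemma} \label{l3.2}
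Let $Y\geq m$, and let $t\in\bbC^\Lambda$ be supported in $\cB$ with
$\|t\|_\infty\leq e^{-2m^2}$. There is a trigonometric polynomial $w$ of degree at
most $Y^{4\tau+2}$ such that $\|w\|_\infty\leq me^{m^2}\|t\|_\infty$ and
\begin{equation}
|F(\wt w-z)-F(t-z)|\leq e^{-Y},\quad|z|\leq R/2.   \label{3.7}
\end{equation}
\end{lemma}
\begin{proof}
Put $\theta_x=\theta_0+x\alpha$ and
\[
\cB'=\{x\in\Lambda\,|\,\dist(x,\cB)\leq Y^2\},\quad
\delta=\kappa(2Y^2)^{-\tau}/2,\quad q=\lceil Y/\delta^2\rceil.
\]
For $a\in\cB$, let $\cB'_a$ be the set of $x\in\cB'\setminus\{a\}$ with
$\|(x-a)\alpha\|_\bbT<\delta$. By \eqref{1.2}, each interval of radius $Y^2$
contains at most one such $x$. So $|\cB_a'|\leq m$. Define
\[
w_a(\theta)=\cos^{2q}(\pi(\theta-\theta_a))\prod_{x\in\cB'_a}
\frac{e^{2\pi i\theta}-e^{2\pi i\theta_x}}{e^{2\pi i\theta_a}-e^{2\pi i\theta_x}}.
\]
On $\bbR$, each factor of the product is at most $N^\tau/\kappa\leq e^m$ in
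modulus. Hence $\|w_a\|_\infty\leq e^{m^2}$. Moreover, $w_a(\theta_a)=1$ and
$w_a(\theta_x)=0$ for $x\in\cB_a'$. At all other $x\in\cB'$ we have
$|w_a(\theta_x)|\leq e^{m^2-2Y}$, because $\cos^{2q}(\pi s)\leq e^{-\pi^2qs^2}$
for $|s|\leq1/2$.

The polynomial $w=\sum_{a\in\cB}t(a)w_a$ has degree at most
$q+m\leq Y^{4\tau+2}$ and obeys the stated bound. Also $|\wt w-t|\leq e^{-Y}$ on
$\cB'$, and $|\wt w-t|\leq1$ on $\Lambda$. Since $e^{-cY^2}\leq e^{-Y}$,
Lemma \ref{l3.1}\,$(iv)$ gives \eqref{3.7}.
\end{proof}

\section{Separation of Eigenvalues at All Phases} \label{s4}

We keep the notation of Section \ref{s3}. Fix an integer $B\geq4\tau+3$, and put
\begin{equation}
m_0=m,\qquad m_{j+1}=m_j^B,\quad0\leq j\leq7.   \label{4.1}
\end{equation}
Each $m_j$ is bounded by a fixed power of $\log N$. For large $N$, $m_{j+1}$
exceeds any fixed polynomial in $m_0,\dots,m_j$ of total degree less than $B$. We
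use this without further comment.

The first lemma contains the count of dimensions described in the introduction.

\begin{lemma} \label{l4.1}
Let $X$ be large. Let $\phi(s,\zeta)$ be holomorphic for $|s|<2$, $|\zeta|<20$,
with $|\phi|\leq1$ and $|\phi(s,1)|\geq e^{-X}/2$ for all $s\in[-1,1]$. Then
\begin{equation}
\operatorname{area}\Big\{\zeta\in\bbC\,\Big|\,|\zeta|\leq1,\;
\min_{s\in[-1,1]}|\phi(s,\zeta)|\leq e^{-X^4}\Big\}\leq e^{-X^3/C}.   \label{4.2}
\end{equation}
\end{lemma}
\begin{proof}
A Taylor polynomial $P$ of $\phi$, of total degree $d\leq CX^4$, satisfies
$|P-\phi|\leq e^{-X^4}$ for $|s|\leq1$, $|\zeta|\leq10$. For $s\in[-1,1]$, apply
Lemma \ref{l2.1} to $P(s,\cdot)/2$ on the disk $|\zeta-1|<8$. It shows that the
set in \eqref{4.2} lies within distance $r=e^{-X^3/C}$ of
\[
\mathcal N=\{\zeta\in\bbC\,|\,|\zeta|\leq5,\;P(s,\zeta)=0
\text{ for some }s\in[-1,1]\}.
\]

We claim that $\mathcal N$ lies in a real algebraic curve of degree at most
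$2d^2$. Let $Q$ be an irreducible factor of $P$. If $Q$ does not involve $\zeta$,
it contributes nothing to $\mathcal N$, since $P(s,1)\neq0$. If $Q$ does not
involve $s$, it contributes at most one point. Otherwise, let $Q^*$ be obtained
from $Q$ by conjugating the coefficients, and let $\mathcal R(\zeta,\omega)$ be
the resultant in $s$ of $Q(s,\zeta)$ and $Q^*(s,\omega)$. These polynomials are
coprime, because the first is irreducible and involves $\zeta$, while the second
does not. So $\mathcal R$ is a nonzero polynomial of degree at most
$2(\deg Q)^2$. If $s$ is real and $Q(s,\zeta)=0$, then $Q^*(s,\bar\zeta)=0$, and
hence $\mathcal R(\zeta,\bar\zeta)=0$. Taking a nonzero real or imaginary part of
$\mathcal R(\zeta,\bar\zeta)$ and multiplying over all $Q$ proves the claim.

Inside a fixed disk, the $r$-neighborhood of the zero set of a nonzero real
polynomial of degree $D$ has area at most $CD^2r$ for $r\leq1$ \cite{Wo93}. This
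gives \eqref{4.2}.
\end{proof}

Given a base point $(v_0,\theta_0,E_0)$, define $W_{v,\theta}\in\bbC^\Lambda$ by
\begin{equation}
W_{v,\theta}(x)=v(\theta+x\alpha)-v_0(\theta_0+x\alpha).   \label{4.3}
\end{equation}
Thus $T(W_{v,\theta})=H_\Lambda(v,\theta)-E_0$.

\begin{lemma} \label{l4.2}
Let $N$ be large and $X\in\{m_1,\dots,m_6\}$. Let $\cZ$ be a $\sigma$-compact set
of triples $(v,\theta,E)$ with $(v,E)\in\cP$ and $\theta\in[0,1]$. Suppose that
for each base point $(v_0,\theta_0,E_0)\in\cZ$ there are a number
$\rho\in[e^{-X},1]$, a holomorphic function $g$ on $\{\|W\|_\infty<\rho\}$ with
$|g|\leq1$, and a trigonometric polynomial $w$ of degree at most $X$ with
$\|w\|_\infty\leq\rho/100$, such that:\\
$(a)$ $|g(\wt w)|\geq e^{-X}$.\\
$(b)$ $|g(W_{v,\theta})|\leq e^{-X^4}$ for all $(v,\theta,E)\in\cZ$ with
$\|v-v_0\|_\infty$, $|\theta-\theta_0|$, $|E-E_0|\leq e^{-4X}$.\\
Then the probability that $(v_*+\xi,\theta,E)\in\cZ$ for some $\theta$ and $E$ is
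at most $e^{-X}$.
\end{lemma}
\begin{proof}
Condition on the $\xi_k$ with $|k|>X$. The potential is then determined by
$\hat v=(\hat v_k)_{|k|\leq X}\in\bbC^{2X+1}$, whose density is at most
$e^{CX^2}$. Cover the range of $(\hat v,\theta,E)$ by at most $e^{CX^2}$ cubes, so
small that any two points of one cube are $e^{-4X}$-close in the sense of $(b)$.
Fix a cube that meets $\cZ$, and let $\cT$ be the set of $\hat v$ that occur among
the points of $\cZ$ in this cube. It suffices to show that $\cT$ has Lebesgue
measure at most $e^{-X^3/C}$.

Take one of these points as base point, with the corresponding $\rho$, $g$, $w$.
By Cauchy's estimates, $g$ is Lipschitz with constant $Ce^X$ on the ball
$\|W\|_\infty\leq\rho/2$. Since $|g(0)|\leq e^{-X^4}$, condition $(a)$ forces
$\|w\|_\infty\geq e^{-3X}$. For $v$ corresponding to a point of $\cT$, put
\[
W(s,\zeta)=W_{v+\zeta w,\;\theta_0+se^{-4X}},\quad|s|<2,\;|\zeta|<20.
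\]
Near the real axis, $|v'|\leq C$ and $|w'|\leq CX^2$. Hence
$\|W(s,\zeta)-\zeta\wt w\|_\infty\leq e^{-3X}$. It follows that
$\phi(s,\zeta)=g(W(s,\zeta))$ is well defined and satisfies the hypotheses of
Lemma \ref{l4.1}.

If $v+\zeta w$ also corresponds to a point of $\cT$, then
$|\zeta|\leq e^{-4X}/\|w\|_\infty\leq1$. By $(b)$, such a $\zeta$ belongs to the
set in \eqref{4.2}. The coefficient vector of $w$ has Euclidean norm at most one.
So each complex line in this direction meets $\cT$ in a set of area at most
$e^{-X^3/C}$. The orthogonal projection of $\cT$ along this direction has measure
at most one, and Fubini's theorem completes the proof.
\end{proof}

We now come to the main estimate.

\begin{proposition} \label{p4.3}
For almost every $v\in\cA_h$ the following holds. Let $\cC\subset\bbC$ be compact
and $0<c<\min_\cC L$. Then there are $A$ and $N_*$ such that, for every interval
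$\Lambda$ of length $N\geq N_*$, every $\theta\in\bbR$ and every $E\in\cC$, with
$K=\exp((\log N)^A)$:\\
$(i)$ The disk $|z-E|\leq1/K$ contains at most one eigenvalue of $H_\Lambda$.\\
$(ii)$ If $E\notin\sigma(H_\Lambda)$, then
\begin{equation}
|G_\Lambda(E)(a,b)|\leq\frac{Ke^{-c|a-b|}}{\dist(E,\sigma(H_\Lambda))},\quad
a,b\in\Lambda.   \label{4.4}
\end{equation}
\end{proposition}
\begin{proof}
It suffices to fix $v_*$ and rational $c$, $\gamma$, $C_0$, and to prove that
almost surely $(i)$ and $(ii)$ hold for large $N$ and all $E$ with $(v,E)\in\cP$.
By translation, we may assume $\Lambda=[1,N]$ and $\theta\in[0,1]$. Among the
triples $(v,\theta,E)$ with $(v,E)\in\cP$, define two sets:
\begin{itemize}
\item $\cZ_1$ consists of those for which $\|G_\Lambda(z)\|\geq e^{m_3}$ on the
whole disk $|z-E|\leq R/100$.
\item $\cZ_2$ consists of those not in $\cZ_1$ for which the disk
$|z-E|\leq e^{-m_7}$ contains at least two eigenvalues of $H_\Lambda$.
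\end{itemize}
Both sets are $\sigma$-compact. We show that Lemma \ref{l4.2} applies to each.

\smallskip
\noindent\textbf{Step 1: the set $\cZ_1$.} Take $X=m_2$. Given a base point in
$\cZ_1$, let $g=F$ and $\rho=R$. By Lemma \ref{l3.1}\,$(ii)$ and Cauchy's
estimate, there is $t$ supported in $\cB$ with $\|t\|_\infty=e^{-2m^2}$ and
$|F(t)|\geq e^{-3m^3}\geq2e^{-m_1}$. Lemma \ref{l3.2} with $Y=m_1$ provides an
admissible $w$ satisfying $(a)$.

Let $(v,\theta,E)$ be as in $(b)$. Then $|E_0-E|\leq R/100$, so
$\|T(W_{v,\theta})^{-1}\|\geq e^{m_3}$. By Lemma \ref{l3.1}\,$(i)$ and $(iii)$,
$|F(W_{v,\theta})|\leq Ne^{-m_3}\leq e^{-X^4}$. This is $(b)$.

\smallskip
\noindent\textbf{Step 2: a circle free of zeros.} Consider any base point not in
$\cZ_1$. By the second bound in \eqref{3.3}, there is $z_*$ with $|z_*|\leq R/100$
and $|F(-z_*)|\geq e^{-2mm_3}$. Apply Lemma \ref{l2.1} to $F(-z)$ on the disk
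$|z-z_*|<4R/5$. There are at most $Cmm_3$ zeros in $|z-z_*|\leq2R/5$. So for some
$r\in[R/20,R/10]$, the circle $|z|=r$ has distance at least $R/(Cmm_3)$ from
them. On this circle, $|F(-z)|\geq2e^{-m_4}$.

Put $\rho=e^{-m_4}$. By Lemma \ref{l3.1}\,$(iv)$,
\begin{equation}
|F(W-z)|\geq e^{-m_4},\quad|z|=r,\;\|W\|_\infty<\rho.   \label{4.5}
\end{equation}
Hence $F(W-z)$ has a constant number $p\leq m_4$ of zeros
$z_1(W),\dots,z_p(W)$ in $|z|<r$, counted with multiplicity. Their power sums are
contour integrals and so are holomorphic in $W$. Therefore
\begin{equation}
g(W)=\prod_{i\neq j}\big(z_i(W)-z_j(W)\big)   \label{4.6}
\end{equation}
is holomorphic for $\|W\|_\infty<\rho$, and $|g|\leq1$.

\smallskip
\noindent\textbf{Step 3: the set $\cZ_2$.} Take $X=m_6$. Given a base point in
$\cZ_2$, use $\rho$ and $g$ from Step 2. If $(v,\theta,E)$ is as in $(b)$, then
two of the zeros $z_j(W_{v,\theta})$ are at distance at most $2e^{-m_7}$. Thus
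$(b)$ holds.

To verify $(a)$, let $t(b)$, $b\in\cB$, be independent and uniformly distributed
in the disk of radius $\rho^2$, and let $t=0$ off $\cB$. For any
$a_1,a_2\in\bbC$, the mean of $|a_1\zeta+a_2|^{-3/2}$ over $|\zeta|<\rho^2$ is at
most $4\rho^{-3}|a_1|^{-3/2}$. By Lemma \ref{l3.1}\,$(ii)$ and induction on the
number of variables, the expectation of $|F(t-z)|^{-3/2}$ is at most
$e^{3m/2}(4\rho^{-3})^m\leq e^{m_5}$ for each $|z|<R/4$. So we can fix $t$ with
\begin{equation}
\int_{|z|<R/4}|F(t-z)|^{-3/2}\,d^2z\leq e^{m_5}.   \label{4.7}
\end{equation}
Let $w$ be given by Lemma \ref{l3.2} with $Y=4m_5$. Its degree is at most $X$, and
$\|w\|_\infty\leq\rho/100$.

Put $\delta=e^{-2m_5}$, and suppose that $|z_i(\wt w)-z_j(\wt w)|\leq\delta$ for
some $i\neq j$. Divide $F(\wt w-z)$ by the two corresponding linear factors and
apply the maximum principle on $|z|\leq R/4$. This gives
$|F(\wt w-z)|\leq C\delta^2/R^2$ for $|z-z_i(\wt w)|\leq\delta$. By \eqref{3.7},
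$F(t-z)$ obeys a bound of the same form there. The integral in \eqref{4.7} is
then at least $R^3/(C\delta)>e^{m_5}$, a contradiction. Hence
$|g(\wt w)|\geq\delta^{p^2}\geq e^{-X}$, which is $(a)$.

\smallskip
\noindent\textbf{Step 4: conclusion.} The probabilities supplied by
Lemma \ref{l4.2} are summable in $N$. By the Borel--Cantelli lemma, almost surely
and for all large $N$, no triple $(v,\theta,E)$ lies in $\cZ_1\cup\cZ_2$. This
gives $(i)$.

For $(ii)$, take $(v,\theta,E)$ itself as base point and use Step 2 with $W=0$.
The function $F(-z)/\prod_j(z-z_j)$ has no zeros in $|z|\leq r$. By \eqref{4.5},
its modulus is at least $e^{-m_4}$ on the boundary, and hence at $z=0$. At most
one $z_j$ satisfies $|z_j|\leq e^{-m_7}$. Therefore
\[
|F(0)|\geq e^{-m_4}\prod_j|z_j|\geq e^{-m_8}
\min\big(1,\dist(E,\sigma(H_\Lambda))\big).
\]
The distance is bounded, so \eqref{4.4} follows from the first bound in
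\eqref{3.3}.
\end{proof}

\section{The Proof of Theorem \ref{t1.5}} \label{s5}

The rest of the argument is deterministic. Fix $v$ as in
Proposition \ref{p4.3} and a compact set $\cC\subset\cU$. Let $\cC_r$ be the
closed $r$-neighborhood of $\cC$. Choose $\delta>0$ with
$\cC_{3\delta}\subset\cU$ and $0<c<\min_{\cC_{3\delta}}L$, and apply the
proposition to $\cC_{3\delta}$. For intervals of length comparable to $N$, the
letter $K$ now denotes a bound of the form $\exp((\log N)^A)$, where $A$ may
change from line to line. No constant depends on $\theta$.

Let $E\in\cC_{5\delta/2}$ be an eigenvalue of $H_\Lambda$, with $\Lambda$ long. It
is simple and $H_\Lambda$ is symmetric. So its Riesz projection is $uu^\top$ for
a normalized eigenvector $u$. From \eqref{4.4} we get
\begin{equation}
|u(a)u(b)|\leq Ke^{-c|a-b|},\qquad
\lim_{z\to E}\big\|G_\Lambda(z)(I-uu^\top)\big\|\leq K.   \label{5.1}
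\end{equation}
The first bound is obtained by taking the residue. The second follows from the
maximum principle on a disk of radius $1/K$ about $E$. Put
$\beta(u,x)=|u(x)|/\|u\|_\infty$. Since $\|u\|_\infty^2\geq1/|\Lambda|$, we have
\begin{equation}
|u(a)|\leq Ke^{-c|a-x|}\quad\text{if }\beta(u,x)\geq1/2.   \label{5.2}
\end{equation}

Our first task is to remove the factor $K$. We do so by comparing scales.

\begin{lemma} \label{l5.1}
Let $N$ be large, and let $\Lambda$, $\Lambda'$ be intervals of length at most
$10N$ that contain $[x-N,x+N]$. Let $u$ be a normalized eigenvector of $H_\Lambda$
with eigenvalue $E\in\cC_{2\delta}$ and $\beta(u,x)\geq1/2$. Then $H_{\Lambda'}$
has an eigenvalue $E'$ with a normalized eigenvector $u'$ such that
\begin{equation}
|E-E'|+\|u-u'\|\leq e^{-cN/2},\qquad|\beta(u,x)-\beta(u',x)|\leq e^{-cN/3}.
\label{5.3}
\end{equation}
\end{lemma}
\begin{proof}
Let $\varphi$ be the restriction of $u$ to $[x-N,x+N]$. By \eqref{5.2},
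\[
\|u-\varphi\|+\|(H_{\Lambda'}-E)\varphi\|\leq Ke^{-cN}.
\]
Also $\|u\|\geq1$. So by \eqref{4.4}, $H_{\Lambda'}$ has an eigenvalue $E'$ with
$|E-E'|\leq Ke^{-cN}$. Let $u'$ be a normalized eigenvector for $E'$. Apply the
second bound in \eqref{5.1}, for $\Lambda'$, to the vector
$(H_{\Lambda'}-E')\varphi$. It gives $\|\varphi-su'\|\leq Ke^{-cN}$ with
$s=u'^\top\varphi$. Since $u$ and $u'$ are normalized and have norms at most $K$,
we get $|s^2-1|\leq Ke^{-cN}$. After a change of sign of $u'$ if necessary, the
first bound in \eqref{5.3} follows. It implies the second, because
$\|u\|_\infty\geq(10N)^{-1/2}$.
\end{proof}

Put $N_k=2^kN_0$ and $\Lambda_k(x)=[x-N_k,x+N_k]$. Here $N_0$ is fixed so large
that Lemma \ref{l5.1} applies for $N\geq N_0$ and
$\sum_{k\geq0}e^{-cN_k/3}\leq\min(1/8,\delta/4)$. Let $c'=c/18$.

\begin{lemma} \label{l5.2}
Let $\Lambda=[-N,N]$ with $N\geq2N_0$, and let $|x|\leq N/2$.\\
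$(i)$ Let $u$ be a normalized eigenvector of $H_\Lambda$ with eigenvalue
$E\in\cC_\delta$ and $\beta(u,x)=1$. For each $k$ with $N_k\leq N/2$, there is a
normalized eigenvector $u^{(k)}$ of $H_{\Lambda_k(x)}$, with eigenvalue within
$\delta/4$ of $E$, such that
\begin{equation}
\beta(u^{(k)},x)\geq7/8,\qquad\|u-u^{(k)}\|\leq2e^{-cN_k/2}.   \label{5.4}
\end{equation}
Moreover,
\begin{equation}
|u(n)|\leq Ce^{-c'|n-x|},\quad n\in\Lambda.   \label{5.5}
\end{equation}
$(ii)$ For $n\in\Lambda$,
\begin{equation}
\int_{\cC_\delta}|G_\Lambda(z)(x,n)|\,d^2z\leq Ce^{-c'|n-x|}.   \label{5.6}
\end{equation}
The constant $C$ is independent of $N$, $x$ and $\theta$.
\end{lemma}
\begin{proof}
Let $N_l\leq N/2<N_{l+1}$. Apply Lemma \ref{l5.1} successively along the chain
\begin{equation}
\Lambda\supset\Lambda_l(x)\supset\Lambda_{l-1}(x)\supset\dots\supset
\Lambda_0(x).   \label{5.7}
\end{equation}
By the choice of $N_0$, its hypotheses persist, and summing the errors gives
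\eqref{5.4}. If $|n-x|\leq N_0$, then \eqref{5.5} follows from \eqref{5.2} for
$u^{(0)}$. Otherwise, take the largest $k\leq l$ with $N_k<|n-x|$. Then
$u^{(k)}(n)=0$ and $|n-x|\leq6N_k$, so \eqref{5.4} gives \eqref{5.5}.

For $(ii)$, let $\Lambda'$ be the interval preceding $\Lambda_k=\Lambda_k(x)$ in
\eqref{5.7}. Let $d(z)$ be the distance from $z$ to
$\sigma(H_{\Lambda'})\cup\sigma(H_{\Lambda_k})$. The resolvent identity reads
\[
G_{\Lambda'}(z)(x,n)-G_{\Lambda_k}(z)(x,n)
=-\sum_{(y,y')}G_{\Lambda_k}(z)(x,y)\,G_{\Lambda'}(z)(y',n),
\]
where $y$ is an endpoint of $\Lambda_k$ and $y'\in\Lambda'\setminus\Lambda_k$ is
adjacent to it. By \eqref{4.4}, the left side is bounded by $Kd(z)^{-1}$ and the
right side by $Ke^{-cN_k}d(z)^{-2}$. Both are therefore bounded by the geometric
mean $Ke^{-cN_k/2}d(z)^{-3/2}$. Since
$\int_{\cC_\delta}d(z)^{-3/2}\,d^2z\leq CN_k$, summation along \eqref{5.7} gives
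\[
\int_{\cC_\delta}|G_\Lambda(z)(x,n)-G_{\Lambda_k}(z)(x,n)|\,d^2z
\leq Ce^{-cN_k/3}.
\]
Now \eqref{5.6} follows in the same way as \eqref{5.5}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.5}\,$(i)$ and $(ii)$]
Fix $\theta$, and let $\Lambda=[-N,N]$. For each eigenvalue of $H_\Lambda$ in
$\cC_\delta$, choose a normalized eigenvector and a site where its modulus is
largest. Call this site its center.

Consider the eigenvectors with a given center $x$, where $|x|\leq N/2$. By
\eqref{5.5}, they lie in a translate of a fixed compact subset of $\ell^2(\bbZ)$.
Any two of them satisfy $1=u^\top(u-u')\leq C\|u-u'\|$. So their number is bounded
by a constant.

Let $N\to\infty$ along a subsequence such that, for each center, this number is
eventually constant and the eigenvalues and eigenvectors converge. The limits form
a family $(E_j,u_j,x_j)_{j\in J}$, with a bounded number of indices for each
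center, such that $E_j\in\cC_\delta$ and
\begin{equation}
H_\theta u_j=E_ju_j,\quad u_j^\top u_k=\delta_{jk},\quad
|u_j(n)|\leq Ce^{-c'|n-x_j|}.   \label{5.8}
\end{equation}
By Schur's test, the matrix $\Phi=(u_j(n))_{n\in\bbZ,\,j\in J}$ and its transpose
are bounded on $\ell^p$, $1\leq p\leq\infty$, with norms at most $C$. Let
$D=\operatorname{diag}(E_j)$. Then
\begin{equation}
\Phi^\top\Phi=I,\quad H_\theta\Phi=\Phi D,\quad\Phi^\top H_\theta=D\Phi^\top.
\label{5.9}
\end{equation}
So $\Pi=\Phi\Phi^\top$ is a bounded projection commuting with $H_\theta$, and on
$\ran\Pi$ the operator $H_\theta$ is similar to $D$.

We claim that $H_\theta|_{\ker\Pi}$ has no spectrum in $\cC$. Let $\chi$ be a
smooth function supported in $\cC_\delta$ and equal to one near $\cC$. For
$E\in\cC$, put
\[
G^{\rm reg}_\Lambda(E)=-\frac1\pi\int_\bbC\frac{\bar\partial\chi(z)}{z-E}\,
G_\Lambda(z)\,d^2z.
\]
All poles of $G_\Lambda$ in $\cC_\delta$ are simple. The Cauchy--Pompeiu formula
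therefore gives, for $E\notin\sigma(H_\Lambda)$,
\[
G_\Lambda(E)=G^{\rm reg}_\Lambda(E)+\sum_\lambda\frac{\chi(\lambda)}{\lambda-E}\,
u_\lambda u_\lambda^\top,
\]
where $\lambda$ runs over the eigenvalues of $H_\Lambda$ in $\cC_\delta$. Hence,
for all $E\in\cC$,
\begin{equation}
(H_\Lambda-E)G^{\rm reg}_\Lambda(E)=G^{\rm reg}_\Lambda(E)(H_\Lambda-E)
=I-\sum_\lambda\chi(\lambda)u_\lambda u_\lambda^\top.   \label{5.10}
\end{equation}

We pass to the limit entry by entry. By \eqref{5.6}, along a further subsequence
the entries of $G^{\rm reg}_\Lambda(E)$ converge to those of a matrix
$G^{\rm reg}$ with $|G^{\rm reg}(a,b)|\leq Ce^{-c'|a-b|}$. This matrix defines a
bounded operator. In the sum in \eqref{5.10}, the eigenvectors centered outside
$[-N/2,N/2]$ contribute at most $NKe^{-cN/3}$ to a fixed entry, by \eqref{5.2}.
Dominated convergence applies to the other terms, by \eqref{5.5}. We obtain
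\[
(H_\theta-E)G^{\rm reg}=G^{\rm reg}(H_\theta-E)=I-\Phi\chi(D)\Phi^\top.
\]
The right side is the identity on $\ker\Pi$. So $(I-\Pi)G^{\rm reg}$ inverts
$H_\theta-E$ on $\ker\Pi$, which proves the claim.

It follows that every root vector of $H_\theta$ with eigenvalue $E\in\cC$ lies in
$\ran\Pi$, and so is an eigenvector. Since eigenspaces are one-dimensional, these
eigenvalues are algebraically simple, and they are exactly the $E_j$ that lie in
$\cC$. Moreover, $\Pi(\Delta)=\Phi\mathbf 1_\Delta(D)\Phi^\top$. The space
$\ker\Pi(\cC)$ is the direct sum of $\ker\Pi$ and the closed span of the $u_j$
with $E_j\notin\cC$. On neither summand does $H_\theta$ have spectrum in the
interior of $\cC$. This proves $(ii)$.

It remains to improve the decay rate. For each $k$, $H_{\Lambda_k(x_j)}$ has only
finitely many normalized eigenvectors. So \eqref{5.4} passes to the limit and
holds for $u=u_j$, $x=x_j$ and every $k$. Given $n$, take the least $k$ with
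$N_k\geq2|n-x_j|$. Then \eqref{5.2} for $u^{(k)}$ and \eqref{5.4} give
\[
|u_j(n)|\leq(K+2)e^{-c|n-x_j|}\leq Ce^{-(c-\varepsilon/2)|n-x_j|}.
\]
Finally, cover $\cC$ by finitely many compact subsets on each of which $L$ varies
by less than $\varepsilon/4$. On each of them, $\delta$ and $c$ can be chosen so
that $c>L-\varepsilon/2$. This yields \eqref{1.9}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.5}\,$(iii)$]
Let
\[
\cX=\{(\theta,E,u)\in\bbR\times\cU\times\ell^2(\bbZ)\,|\,H_\theta u=Eu,\;
u^\top u=1\}.
\]
The group $\bbZ^2\times\{\pm1\}$ acts on $\cX$ by
\begin{equation}
(\theta,E,u)\mapsto(\theta+l+k\alpha,\,E,\,\pm u(\cdot+k)),\quad l,k\in\bbZ.
\label{5.11}
\end{equation}
The action is free, since $\alpha$ is irrational. It is properly discontinuous,
since $u(\cdot+k)\to0$ weakly as $|k|\to\infty$, uniformly for $u$ in a compact
set. We shall use that two normalized eigenvectors $u$, $u'$ of the same
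$H_\theta$ satisfy
\begin{equation}
u^\top u'=0\quad\text{unless }u'=\pm u.   \label{5.12}
\end{equation}

We show that $\cX$ is a one-dimensional manifold with local coordinate $\theta$,
on which $E$ is $C^\infty$. By \eqref{5.11}, it suffices to work near a point
$(\theta_0,E_j,u_j)$ with $E_j\in\cC$ and $x_j=0$. Let $u^{(0)}$ be the
approximation to $u_j$ in \eqref{5.4}. Its eigenvalue is simple. So it extends to
a real-analytic normalized eigenpair $(E^{(0)}(\theta),u^{(0)}(\theta))$ of
$H_{\Lambda_0(0)}$ on a compact interval $I$ centered at $\theta_0$. We take $I$
so short that $E^{(0)}(\theta)\in\cC_{3\delta/2}$ and
$\beta(u^{(0)}(\theta),0)\geq3/4$ on $I$.

Now apply Lemma \ref{l5.1} along the increasing intervals $\Lambda_k(0)$. We
obtain normalized eigenpairs $(E^{(k)}(\theta),u^{(k)}(\theta))$, and the $k$th and
$(k+1)$st differ by at most $e^{-cN_k/2}$. By Proposition \ref{p4.3}\,$(i)$, each
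choice is unique, so each pair is real-analytic on $I$. They converge uniformly to
a continuous branch $(\theta,E(\theta),u(\theta))\in\cX$.

By \eqref{4.4} and a Neumann series on a circle about $E^{(k)}(\theta)$, the
function $E^{(k)}$ extends holomorphically and boundedly to a disk of radius $1/K$
about each point of $I$. Here $K$ refers to the scale $N_k$. Hence
$\|E^{(k)}\|_{C^s(I)}\leq C_sK^s$ for every $s$. Apply the interpolation
inequality $\|f\|_{C^s}^2\leq C_{s,I}\|f\|_{C^0}\|f\|_{C^{2s}}$ to
$f=E^{(k+1)}-E^{(k)}$. It shows that the convergence holds in every $C^s(I)$, so
$E(\cdot)$ is $C^\infty$.

At $\theta_0$ we have $\|u(\theta_0)-u_j\|\leq4e^{-cN_0/2}$ and
$\|u_j\|\leq\exp((\log N_0)^A)$. Thus, if $N_0$ was chosen large enough,
\eqref{5.12} gives $u(\theta_0)=u_j$. Again by \eqref{5.12}, every point of $\cX$
close to $(\theta_0,E_j,u_j)$ lies on this branch. This proves the assertion about
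$\cX$.

The quotient $\cY$ of $\cX$ by the action \eqref{5.11} is therefore a
one-dimensional manifold without boundary, and $E$ defines a $C^\infty$ map from
$\cY$ to $\cU$. By \eqref{5.8}, each orbit with $E\in\cC$ meets the compact subset
of $\cX$ given by $\theta\in[0,1]$, $E\in\cC$ and $|u(n)|\leq Ce^{-c'|n|}$. So the
map is proper, and its image is closed in $\cU$. The image is contained in
$\Sigma$. By part $(ii)$, the eigenvalues of $H_\theta$ in $\cU$ are dense in
$\Sigma\cap\cU$. Hence the image equals $\Sigma\cap\cU$.

Finally, suppose that $E(\theta)$ is constant along a branch near some $\theta$.
Choose $s=l+k\alpha\to0$ with $|k|\to\infty$. Then $u(\theta+s)(\cdot-k)$ is a
normalized eigenvector of $H_\theta$ with eigenvalue $E(\theta)$, so it equals
$\pm u(\theta)$. But it tends weakly to zero, which is a contradiction.
\end{proof}

\section{The Proof of Theorem \ref{t1.2}} \label{s6}

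\begin{proof}[Proof of sufficiency of condition $(i)$, and of
Corollary \ref{c1.3}]
Assume that $L>0$ on $\bbC$. Apply Theorem \ref{t1.5} to a closed disk $\cC$ whose
interior contains $\Sigma$. The spectrum of $H_\theta|_{\ker\Pi(\cC)}$ is
contained in $\Sigma$ and misses the interior of $\cC$. It is therefore empty, so
$\Pi(\cC)=I$. Together with \eqref{5.9}, this gives
\begin{equation}
\Phi^{-1}=\Phi^\top,\qquad H_\theta=\Phi D\Phi^{-1}.   \label{6.1}
\end{equation}
By \eqref{5.8}, the $u_j$ form a uniformly localized Riesz basis, with constants
independent of $\theta$. This is $(iii)$, which trivially implies $(ii)$.

The manifold $\cY$ is now compact, since it is mapped properly onto $\Sigma$. It
is thus a finite union of circles, and $\Sigma$ is a finite union of closed
$C^\infty$ curves.

Corollary \ref{c1.3} follows from \eqref{6.1} and the boundedness of $\Phi$ and
$\Phi^\top$ on $\ell^p$. For the second bound in \eqref{1.8}, use \eqref{5.8} in
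the formula $f(H_\theta)(a,b)=\sum_jf(E_j)u_j(a)u_j(b)$.
\end{proof}

\begin{proof}[Proof of necessity of condition $(i)$]
This part holds for every $v\in\cA_h$. Let $\{u_j\}$ be a Riesz basis of
eigenvectors of $H_\theta$ satisfying \eqref{1.7}. The eigenvalues $E_j$ are
distinct, so $u_j^\top u_k=0$ for $j\neq k$. By completeness,
$u_j^\top u_j\neq0$, and the coefficient functionals of the basis are
$u_j^\top/(u_j^\top u_j)$. They are uniformly bounded and
$\inf_j\|u_j\|>0$. Hence $\inf_j|u_j^\top u_j|>0$. The vectors of a Riesz basis
are uniformly separated. So, by \eqref{1.7} and compactness, only a bounded number
of them share a center.

It follows that $\sum_j(1+x_j^2)^{-1}|E_j-z|^{-1}$ is locally integrable in $z$,
and hence finite for almost every $z\in\bbC$. For such $z$, put
\[
\psi=\sum_j\frac{u_j(0)}{(E_j-z)\,u_j^\top u_j}\,u_j.
\]
Then $|\psi(n)|\leq C_ze^{-c|n|/2}$ and $(H_\theta-z)\psi=\delta_0$. On at least
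one half-line, $\psi$ is a nonzero solution of the homogeneous equation. The
transfer matrices have determinant one, so their norms along that half-line grow
at least like $e^{c|n|/2}$. By \eqref{2.2}, $L(z)\geq c/2$. Since $L$ is
continuous, this holds for all $z\in\bbC$.
\end{proof}

\section{Some Remarks} \label{s7}

\begin{remark} \label{r7.1}
No real-valued $v$ satisfies condition $(iii)$ of Theorem \ref{t1.2}. Suppose that
one does. We may take the bases to be real and orthonormal, with \eqref{1.7}
holding uniformly in $\theta$.

If $\theta_i\to\theta_0$, then a subsequence of the bases converges, center by
center, to an orthonormal basis of eigenvectors of $H_{\theta_0}$. Since
eigenvalues are simple, this limit contains every real unit eigenvector $u$ of
$H_{\theta_0}$, up to sign. So for $\theta$ near $\theta_0$, $H_\theta$ has a real
unit eigenvector $u(\theta)$ with $\|u(\theta)-u\|\leq1/2$. It is unique by
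orthogonality. By compactness, it and its eigenvalue $E(\theta)$ are continuous.

By translation and compactness, we can choose $\theta_0$ and $u$ so that
$E(\theta_0)$ is the largest eigenvalue over all phases. For small $s>0$, the
function $E(\theta+s)-E(\theta)$ is nonnegative at $\theta_0-s$ and nonpositive at
$\theta_0$. It therefore vanishes at some $\theta$ in between. Take $s=l+k\alpha$
with $|k|$ large. Then $u(\theta)$ and $u(\theta+s)(\cdot-k)$ are linearly
independent eigenvectors of $H_\theta$ with the same eigenvalue, which is
impossible.
\end{remark}

\begin{remark} \label{r7.2}
Condition $(i)$ of Theorem \ref{t1.2} defines an open subset of $\cA_h$, since $L$
is continuous and tends to infinity with $|E|$, locally uniformly in $v$. By
Herman's subharmonicity argument \cite{He83}, this subset contains every
trigonometric polynomial $\sum_{|k|\leq d}\hat v_ke^{2\pi ik\theta}$ with $d\geq1$
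and $|\hat v_d|>1$.

An example is the almost Mathieu potential $2\lambda\cos(2\pi\theta)$ with
$\lambda>1$. It has Cantor spectrum \cite{AJ09} and no eigenvalues for a dense set
of phases \cite{JS94}. Yet almost every sufficiently small complex perturbation of
it has a spectrum consisting of finitely many closed curves, and a uniformly
localized Riesz basis of eigenvectors at every phase.
\end{remark}

\begin{remark} \label{r7.3}
We indicate the limits of our results. Some arithmetic condition on $\alpha$ is
needed, since Gordon's argument \cite{Go76} excludes eigenvalues for sufficiently
Liouville frequencies. The curves in Theorem \ref{t1.2} are not asserted to be
simple, disjoint or immersed. The proof does not decide whether a given potential
is exceptional. Finally, necessity is proved for uniformly localized Riesz bases.
We leave open whether, for almost every $v$, a zero of $L$ rules out every Riesz
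basis of root vectors.
\end{remark}

\end{document}
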